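\documentclass{amsart}

\usepackage{amsfonts, amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\keywords{Trace estimates, optimal constants, extremisers, Hardy--Littlewood--Sobolev inequality}

\title{The sharp trace theorem for general measures in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal constant in Adams' trace theorem from $\dot H^s(\R^d)$ to $L^p(\mu)$, over all measures $\mu$ with $n$-dimensional growth, for every admissible $s$ and every sufficiently large integer $n$. Equality holds only for flat measures, and we identify the extremisers. We also prove that the sharp Young inequality for Gaussian kernels holds for such measures, with no restriction on $n$.
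\end{abstract}

\maketitle

\section{Introduction}
Let $0<n\le d$ and $s\in(\frac{d-n}{2},\frac d2)$, and put $p=\frac{2n}{d-2s}$. The trace theorem of Adams \cite{Adams} says that $\dot H^s(\R^d)$ embeds in $L^p(\mu)$, for a Borel measure $\mu$ on $\R^d$, exactly when
\[
F_n(\mu)=\sup_{x_0\in\R^d,\,r>0}\frac{\mu(B(x_0,r))}{v_nr^n}<\infty\,,\qquad\text{where } v_n=\frac{\pi^{n/2}}{\Gamma(\frac n2+1)}\,.
\]
The norm of the embedding is known when $\mu$ is surface measure on a plane or a round sphere, where it follows from the sharp Hardy--Littlewood--Sobolev inequality of Lieb \cite{Lieb}. For $\mathbb S^{d-1}$, the norm and the extremisers were found by Bez, Machihara and Sugimoto \cite{BMS} and by Beckner \cite{Becknermulti}, following the $L^2$ result of Ruzhansky and Sugimoto \cite{RS}.

These results depend on the symmetry of $\mu$, and leave open how large the norm can be for a curved, singular or fractal measure. We show that, when $n$ is large, no measure is worse than a flat one. The result is naturally stated using the Gaussian density
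\[
\Theta_n(\mu)=\sup_{x_0\in\R^d,\,t>0}\Big(\frac t\pi\Big)^{n/2}\int e^{-t|x-x_0|^2}\,\dd\mu(x)\,.
\]
This is comparable to $F_n(\mu)$, and the layer cake formula gives $\Theta_n(\mu)\le F_n(\mu)$. Both quantities equal $1$ for Hausdorff measure $\mathcal H^n$ on an $n$-plane. Set
\[
\mathbf C(d,s,n)=\frac{1}{(4\pi)^{s}}\,\frac{\Gamma(\frac d2-s)\,\Gamma(\frac{n-d}2+s)}{\Gamma(s)\,\Gamma(n-\frac d2+s)}\bigg(\frac{\Gamma(n)}{\Gamma(\frac n2)}\bigg)^{\frac{n-d+2s}{n}}\,.
\]

\begin{theorem}\label{t:trace}
There is an absolute constant $n_0$ with the following property. Let $n\in[n_0,d]$ be real, $s\in(\frac{d-n}2,\frac d2)$ and $p=\frac{2n}{d-2s}$. If $0<\Theta_n(\mu)<\infty$, then
\begin{equation}\label{e:trace}
\|f\|_{L^p(\mu)}^2\le\mathbf C(d,s,n)\,\Theta_n(\mu)^{2/p}\,\|f\|_{\dot H^s(\R^d)}^2
\end{equation}
for all $f\in\dot H^s(\R^d)$. Equality holds with $f\neq0$ if and only if $n$ is an integer, $\mu$ is a multiple of $\mathcal H^n$ on an affine $n$-plane $\Pi$, and
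\[
f=\frac1{|\cdot|^{d-2s}}*G\,\dd\mu\,,\qquad G(x)=\frac{c}{(\ell^2+|x-x_0|^2)^{n-\frac d2+s}}\,,
\]
for some $c\in\mathbb C\setminus\{0\}$, $\ell>0$ and $x_0\in\Pi$.
\end{theorem}

Here $\|f\|_{\dot H^s(\R^d)}=\|D^sf\|_{L^2(\R^d)}$ with $D=\sqrt{-\Delta}$, and the trace on $\mu$ is defined by density. In particular, for integers $n\ge n_0$, the constant $\mathbf C(d,s,n)$ is optimal in Adams' theorem under the normalisation $F_n(\mu)\le1$. For example, if $d\ge n_0+1$ and $\mu(B(x_0,r))\le v_{d-1}r^{d-1}$ for all balls, then
\[
\|f\|^2_{L^{\frac{2(d-1)}{d-2}}(\mu)}\le\frac{1}{2\sqrt\pi\,(d-2)}\bigg(\frac{\Gamma(d-1)}{\Gamma(\frac{d-1}2)}\bigg)^{\frac1{d-1}}\|\nabla f\|_{L^2(\R^d)}^2\,,
\]
with the same constant as for a hyperplane.

The norm of the embedding is unchanged when $\mu$ is replaced by the push-forward of $|\Phi'|^n\mu$ under a M\"obius transformation $\Phi$. So $\Theta_n(\mu)$ may be replaced in \eqref{e:trace} by its infimum over these images, and the sharp $L^p$ trace estimate on the sphere from \cite{BMS} then appears as a case of equality. For a submanifold, $\Theta_n$ is the entropy of Colding and Minicozzi \cite{CM}. It is non-increasing under mean curvature flow, and for a proper minimal submanifold it is the density at infinity.

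For general measures, the closest earlier sharp results known to us concern the constant in the exponent of the limiting Moser--Trudinger trace inequalities; see Cianchi \cite{Cianchi} and Fontana and Morpurgo \cite{FM}. Sharp inequalities on smooth submanifolds, such as those of Brendle \cite{Brendle} and of Case and Mengesha \cite{CaseM}, are of a different kind, involving the intrinsic gradient and the mean curvature.

Neither rearrangement nor spherical harmonics are available for a general measure. Our principal tool is a sharp Young inequality for Gaussian kernels, valid for all measures of finite Gaussian density and all $n>0$; see Theorem \ref{t:Young}. It reduces the problem to an inequality in one variable, which we prove for large $n$ under an a priori bound. That bound comes from the centre of mass and second variation argument of Frank and Lieb \cite{FL}, which builds on an idea of Hersch \cite{Hersch}. We also use their argument inductively in the exponent, as Case \cite{Case} did for Sobolev inequalities on the sphere.

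We have not computed $n_0$, and we have not been able to remove the condition $n\ge n_0$. For smaller $n$ we obtain \eqref{e:trace} only up to the factor $\frac{n+2}{n+1}$; see the remarks at the end of the paper.

\section{Proof of Theorem \ref{t:trace}}
We begin by passing to the dual estimate. Let $\mathcal M_n$ be the class of Borel measures on $\R^d$ such that
\begin{equation}\label{e:class}
\int e^{-t|x-x_0|^2}\,\dd\mu(x)\le t^{-n/2}\qquad\text{for all } t>0 \text{ and } x_0\in\R^d\,.
\end{equation}
Such measures have no atoms. The class is preserved by restriction, by translation, and by the dilations which send $\mu$ to $\kappa^n$ times its push-forward under $x\mapsto\kappa x$. We call $\mu$ \emph{flat} if $n$ is an integer and $\mu=\pi^{-n/2}\mathcal H^n$ on an affine $n$-plane. For $\theta\in(0,\frac n2)$ write
\[
q=\frac n{n-\theta}\,,\qquad c_n=\frac{\Gamma(n)}{\Gamma(\frac n2)}\,,\qquad\mathbf A_\theta=c_n^{1-\frac{2\theta}n}\,\frac{\Gamma(\frac n2-\theta)}{\Gamma(n-\theta)}\,.
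\]

\begin{theorem}\label{t:HLS}
Let $n\ge n_0$, $\theta\in(0,\frac n2)$ and $\mu\in\mathcal M_n$. For nonnegative $G\in L^q(\mu)$,
\begin{equation}\label{e:HLS}
I_\theta(G):=\iint\frac{G(x)G(y)}{|x-y|^{2\theta}}\,\dd\mu(x)\dd\mu(y)\le\mathbf A_\theta\|G\|_{L^q(\mu)}^2\,.
\end{equation}
Equality holds with $G\ne0$ if and only if $\mu$ is flat and $G=c(\ell^2+|x-x_0|^2)^{\theta-n}$ for some $c,\ell>0$ and $x_0$ in the support of $\mu$.
\end{theorem}

For flat $\mu$ this is Lieb's inequality. Theorem \ref{t:HLS} is proved in Section \ref{s:HLS}.

\begin{proof}[Proof of Theorem \ref{t:trace}]
Take $\theta=\frac d2-s$, so that $q=p'$. By the formula for the Fourier transform of a Riesz potential,
\[
\|D^{-s}(G\,\dd\mu)\|_{L^2(\R^d)}^2=\frac{\Gamma(\frac d2-s)}{4^{s}\pi^{d/2}\Gamma(s)}\iint\frac{G(x)\overline{G(y)}}{|x-y|^{2\theta}}\,\dd\mu(x)\dd\mu(y)\,.
\]
Applying \eqref{e:HLS} to $\pi^{-n/2}\Theta_n(\mu)^{-1}\mu\in\mathcal M_n$ gives
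\begin{equation}\label{e:dual}
\|D^{-s}(G\,\dd\mu)\|_{L^2(\R^d)}^2\le\mathbf C(d,s,n)\,\Theta_n(\mu)^{2/p}\|G\|_{L^q(\mu)}^2\,.
\end{equation}
Since $\int f\overline G\,\dd\mu=\langle D^sf,D^{-s}(G\,\dd\mu)\rangle$, we obtain \eqref{e:trace}.

If $f$ gives equality, put $G=|f|^{p-2}f$. Then $G$ gives equality in \eqref{e:dual}, and equality in the Cauchy--Schwarz inequality shows that $f$ is a multiple of $D^{-2s}(G\,\dd\mu)$. As the kernel is positive, $G$ has constant argument, so Theorem \ref{t:HLS} identifies $\mu$ and $G$. Conversely, if $G$ gives equality in \eqref{e:dual} and $f=D^{-2s}(G\,\dd\mu)$, then the bound $\|f\|_{\dot H^s}^2\le\|f\|_{L^p(\mu)}\|G\|_{L^q(\mu)}$ forces equality in \eqref{e:trace}.
\end{proof}

\section{Sharp Young inequality for general measures}
Throughout this section $n>0$ is arbitrary. Given $a,a',t>0$, define
\begin{equation}\label{e:param}
Q=aa'+t(a+a')\,,\quad\alpha=\frac{ta'}Q\,,\quad\beta=\frac{ta}Q\,,\quad\sigma=\frac a{1-\alpha}\,,\quad\sigma'=\frac{a'}{1-\beta}\,.
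\end{equation}
With $\gamma=1-\alpha-\beta$, we have $\sigma=\frac{t\gamma}{\alpha(1-\alpha)}$ and $\sigma'=\frac{t\gamma}{\beta(1-\beta)}$. Thus $(\alpha,\beta,t)$, subject to $\alpha,\beta,\gamma,t>0$, is an equivalent set of parameters.

\begin{theorem}\label{t:Young}
If $\mu\in\mathcal M_n$ and $g,h\ge0$, then
\[
\iint g(x)h(y)e^{-t|x-y|^2}\,\dd\mu(x)\dd\mu(y)\le\bigg(\frac{\sigma^{1-\alpha}\sigma'^{\,1-\beta}}{Q}\bigg)^{n/2}\|g\|_{L^{\frac1{1-\alpha}}(\mu)}\|h\|_{L^{\frac1{1-\beta}}(\mu)}\,.
\]
\end{theorem}

For flat $\mu$ through the origin, equality holds when $g=e^{-a|x|^2}$ and $h=e^{-a'|x|^2}$, and the statement is the sharp Young inequality of Beckner \cite{Beckner} and Brascamp and Lieb \cite{BL} with one Gaussian factor. As in Gross \cite{Gross}, our proof moves the exponents, so that entropies appear.

\begin{proof}
We may assume that $\mu$ is nonzero and compactly supported. For $v\in(0,1]$ let $e^{N(v)}$ be the best constant for the parameters $(v\alpha,v\beta,vt)$, and let $e^{\overline N(v)}$ be the claimed constant. Explicitly,
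\[
\tfrac2n\overline N(1)=\alpha\log\tfrac\alpha t+\beta\log\tfrac\beta t+\gamma\log\gamma-(1-\alpha)\log(1-\alpha)-(1-\beta)\log(1-\beta)\,.
\]
It follows that $\overline N(0+)=0$ and $\overline N'(1)=-\frac n2(\alpha\log\sigma+\beta\log\sigma')$.

The operator with kernel $e^{-t|x-y|^2}$ is compact, so at $v=1$ there are nonnegative maximisers $g,h$ of unit norm. Let $(X,Y)$ have law
\[
e^{-N(1)}g(x)h(y)e^{-t|x-y|^2}\,\dd\mu(x)\dd\mu(y)\,.
\]
By the Euler--Lagrange equations, $X$ and $Y$ have densities $\rho=g^{1/(1-\alpha)}$ and $\rho'=h^{1/(1-\beta)}$ with respect to $\mu$, and these are bounded above and below. Replace $g,h$ by $g(1+\varepsilon u_1)$, $h(1+\varepsilon u_2)$, where $u_1,u_2$ are bounded and $\E u_1(X)=\E u_2(Y)=0$. The terms of order $\varepsilon^2$ give
\[
2\E[u_1(X)u_2(Y)]\le\frac\alpha{1-\alpha}\E u_1(X)^2+\frac\beta{1-\beta}\E u_2(Y)^2\,.
\]
Take $u_1=\sqrt{\beta/\alpha}\,(x_j-\E X_j)$ and $u_2=\sqrt{\alpha/\beta}\,(y_j-\E Y_j)$, and sum over $j$. With $V=\E|X-\E X|^2$ and $V'=\E|Y-\E Y|^2$, we find
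\[
t\,\E|X-Y|^2\ge\frac{t\gamma}{1-\alpha}V+\frac{t\gamma}{1-\beta}V'=\alpha\sigma V+\beta\sigma'V'\,.
\]
On the other hand, Jensen's inequality and \eqref{e:class} give
\begin{equation}\label{e:Gibbs}
S(\rho):=-\int\rho\log\rho\,\dd\mu\le\sigma V+\log\int e^{-\sigma|x-\E X|^2}\dd\mu\le\sigma V-\frac n2\log\sigma\,,
\end{equation}
and likewise for $\rho'$. Hence
\[
\alpha S(\rho)+\beta S(\rho')-t\,\E|X-Y|^2\le\overline N'(1)\,.
\]
Now test the inequality with parameter $v<1$ on $\rho^{1-v\alpha}$ and $\rho'^{\,1-v\beta}$. By Jensen's inequality,
\begin{align*}
N(v)&\ge N(1)+\log\E\Big[\big(\rho(X)^\alpha\rho'(Y)^\beta e^{t|X-Y|^2}\big)^{1-v}\Big]\\
&\ge N(1)-(1-v)\overline N'(1)\,.
\end{align*}
The same argument applies at any base point, so $N(w)-N(v)\le(w-v)\overline N'(w)$ for $0<v<w\le1$. Summing over fine partitions gives $N(1)-\overline N(1)\le N(v)-\overline N(v)$. Finally, $N(v)\le v(\alpha+\beta)\log\mu(\R^d)$ by H\"older's inequality, and we let $v\to0$.
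\end{proof}

\subsection*{Reduction to one variable}
Fix $\theta\in(0,\frac n2)$. We now regard $(a,a',t)$, and hence everything in \eqref{e:param}, as random, with density proportional to
\begin{equation}\label{e:weight}
(aa')^{n-\theta-1}\,t^{\theta-1}\,Q^{-n/2}\,e^{-a-a'}\,.
\end{equation}
The law is invariant under exchanging $a$ and $a'$. Two changes of variable will be used.

(i) Put $r=\alpha\sigma=\frac{ta'}{a'+t}$ and $m=a'-r$. Then $a=\sigma-r$, $t=ra'/m$ and $Q=\sigma a'^2/m$. In the variables $(\sigma,\alpha,m)$ the weight \eqref{e:weight} becomes
\[
\sigma^{\frac n2-1}e^{-\sigma}\cdot\alpha^{\theta-1}(1-\alpha)^{n-\theta-1}\cdot m^{\frac n2-\theta-1}e^{-m}\,.
\]
So $\sigma,\alpha,m$ are independent, with laws $\mathrm{Gamma}(\frac n2)$, $\mathrm{Beta}(\theta,n-\theta)$ and $\mathrm{Gamma}(\frac n2-\theta)$. The same holds for $\sigma',\beta,m'$, where $m'=\frac{a^2}{a+t}$. Moreover,
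\begin{equation}\label{e:relations}
\beta=\frac{(1-\alpha)r}{m+r}\,,\qquad\sigma'=\frac{(m+r)^2}{m+\alpha r}\le m+\sigma\,,\qquad m'=m\,\frac{\beta(1-\alpha)}{\alpha(1-\beta)}\,.
\end{equation}

(ii) Put $\delta=\alpha+\beta$, so that $t=\frac{aa'}{a+a'}\frac\delta{1-\delta}$ and $Q=\frac{aa'}{1-\delta}$. Then $\delta$ has law $\mathrm{Beta}(\theta,\frac n2-\theta)$ and is independent of $(a,a')$. The law of $(a,a')$ has density $\frac{\Gamma(n)}{\Gamma(n-\theta)}(a+a')^{-\theta}$ with respect to that of two independent $\mathrm{Gamma}(\frac n2)$ variables.

\begin{corollary}\label{c:reduce}
Let $\mu\in\mathcal M_n$ and $G=c_n^{1/q}\phi^{\theta-n}$ with $\phi>0$, and set
\[
\eta(\sigma)=\sigma^{n/2}e^{\sigma}\int e^{-\sigma\phi}\,\dd\mu\,.
\]
Then $\E\eta(\sigma)=\|G\|_{L^q(\mu)}^q$ and
\begin{equation}\label{e:reduce}
I_\theta(G)\le\mathbf A_\theta\,\E\big[\eta(\sigma)^{1-\alpha}\eta(\sigma')^{1-\beta}\big]\,.
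\end{equation}
If $\mu$ is flat through the origin and $\phi=1+|x|^2$, then $\eta\equiv1$ and equality holds.
\end{corollary}

\begin{proof}
The first claim is Fubini's theorem. Next, write $\phi(x)^{\theta-n}$, $\phi(y)^{\theta-n}$ and $|x-y|^{-2\theta}$ as Gamma integrals in $a$, $a'$ and $t$. Theorem \ref{t:Young} gives
\begin{equation}\label{e:pieces}
\iint e^{-a\phi(x)-a'\phi(y)-t|x-y|^2}\dd\mu(x)\dd\mu(y)\le Q^{-n/2}e^{-a-a'}\eta(\sigma)^{1-\alpha}\eta(\sigma')^{1-\beta}\,,
\end{equation}
with equality in the flat case described. By (i), the weight \eqref{e:weight} has total mass $c_n^{-1}\Gamma(\theta)\Gamma(n-\theta)\Gamma(\frac n2-\theta)$, and \eqref{e:reduce} follows.
\end{proof}

\section{An inequality for the Gamma distribution}
The next result bounds the right-hand side of \eqref{e:reduce}. Its second normalisation removes the neutral direction that comes from dilations.

\begin{proposition}\label{p:gamma}
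For each $K\ge1$ there is $n(K)$ such that the following holds for $n\ge n(K)$ and $\theta\in(0,1]$. Suppose that $0\le\eta(\sigma)\le K\exp(K|\sigma-\frac n2|/\sqrt n)$ for all $\sigma>0$, and that
\begin{equation}\label{e:moments}
\E\eta(\sigma)=1\,,\qquad\E[\eta(\sigma)\log\sigma]=\E\log\sigma\,.
\end{equation}
Then
\[
\E\big[\eta(\sigma)^{1-\alpha}\eta(\sigma')^{1-\beta}\big]\le1-\frac\theta{2n}\,\E\big(\sqrt{\eta(\sigma)}-1\big)^2\,.
\]
\end{proposition}

\begin{proof}
Constants $C,c>0$ depend only on $K$, and $n$ is large. Abbreviate $\eta=\eta(\sigma)$ and
\[
h=\eta-1\,,\qquad k=|\sqrt\eta-1|\,,\qquad\mathcal D=\E k^2\,.
\]
Primes denote the same functions of $\sigma'$. Let $A=\eta^{1-\alpha}-1$ and $B=\eta'^{\,1-\beta}-1$.

The function $F_\alpha(y)=(1-\alpha)y+\alpha-y^{1-\alpha}$ is concave in $\alpha$, is nonnegative, and equals $\frac12(\sqrt y-1)^2$ at $\alpha=\frac12$. Therefore
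\begin{equation}\label{e:F}
\alpha(1-\alpha)(\sqrt y-1)^2\le F_\alpha(y)\le(\sqrt y-1)^2\,.
\end{equation}
Put $\mathcal G=\E F_\alpha(\eta)$. Since $\alpha$ and $\sigma$ are independent and $\E h=0$, we have $\E A=\E B=-\mathcal G$ and $\mathcal G\ge\frac\theta{2n}\mathcal D$. The quantity to be estimated equals $1-2\mathcal G+\E[AB]$, so it suffices to prove that
\begin{equation}\label{e:goal}
\E[AB]\le\mathcal G\,.
\end{equation}
We will use that, for $N=n$ or $N=\frac n2$, the $\mathrm{Beta}(\theta,N-\theta)$ density at $v$ is at most
\begin{equation}\label{e:beta}
2\theta\,v^{-1}(Nv)^\theta(1-v)^{N-2}\,.
\end{equation}

\emph{Step 1: the event $\delta\le\frac1{32}$.} Condition on $\delta$, and set
\[
u=\log\tfrac{2\sigma}n\,,\quad u'=\log\tfrac{2\sigma'}n\,,\quad U=|u|+|u'|\,,\quad T=|\sigma-\tfrac n2|+|\sigma'-\tfrac n2|\,,\quad\xi=\delta+\tfrac\theta n\,.
\]
With $b=\frac a{a+a'}$ we have $\alpha=\delta(1-b)$, $\beta=\delta b$ and $u-u'=\log\frac a{a'}+\log\frac{1-\beta}{1-\alpha}$. The derivative of $u-u'$ with respect to $\log\frac a{a'}$ is
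\[
j=1-\delta\,b(1-b)\Big(\frac1{1-\alpha}+\frac1{1-\beta}\Big)\in[1-\delta,1]\,.
\]
Hence $b$ is a smooth function of $u-u'$, equal to $\frac12$ at $0$, whose derivatives are bounded uniformly in $\delta$. Also, $j$ is the Jacobian of $(\log a,\log a')\mapsto(u,u')$.

Let $\E_0$ denote expectation when $\sigma,\sigma'$ are independent $\mathrm{Gamma}(\frac n2)$ variables. By (ii), the conditional law of $(\sigma,\sigma')$ has density $J$ with respect to $\E_0$, where
\[
\log J=\log\frac{\Gamma(n)}{\Gamma(n-\theta)(a+a')^{\theta}}+\alpha\sigma+\beta\sigma'+\frac n2\log\big((1-\alpha)(1-\beta)\big)-\log j\,.
\]
Thus $J\le Ce^{U+\delta T}$, and the derivatives of $\log J$ in $(u,u')$ of orders one to three are $O(n\xi e^U)$. Both $U$ and $T$ increase along rays from the origin of the $(u,u')$-plane. So, if $P$ is the second order Taylor polynomial of $J$ at the origin,
\begin{equation}\label{e:Taylor}
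|J-J(0,0)|\le Cn\xi\,Ue^{4U+\delta T}\,,\qquad|J-P|\le Cn\xi(1+n\xi)^2U^3e^{4U+\delta T}\,.
\end{equation}

The Gamma law satisfies $\E e^{v|\sigma-n/2|}\le2e^{nv^2/2}$ for $0\le v\le\frac12$, and $\E[e^{16|u|}|u|^i]\le Cn^{-i/2}$ for $0\le i\le12$. Put $W=(1+\eta)(1+\eta')e^{4U+\delta T}$. The hypothesis on $\eta$ and two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{e:CS}
\E_0[kk'\,WU^i]\le\mathcal D\,\big(\E_0[W^2U^{2i}]\big)^{1/2}\le Cn^{-i/2}e^{8n\delta^2}\mathcal D\qquad(0\le i\le3)\,.
\end{equation}

Write $A=h+A_1+A_2$, where $A_1=\eta^{1-\delta/2}-\eta$ depends only on $\sigma$. We have $|\alpha-\frac\delta2|\le C\delta U$, and $y^{1-v}|\log y|\le C|\sqrt y-1|(1+y)$ for $0\le v\le\frac12$. Hence
\[
|h|\le Ck(1+\eta)\,,\quad|A_1|+|A_2|\le C\delta\,k(1+\eta)\,,\quad|A_2|\le C\delta U\,k(1+\eta)\,.
\]
The same holds for $B$. By \eqref{e:moments}, $\E h=\E[hu]=0$, so $\E_0[Phh']=0$ and $\E_0[A_1h']=0$. Now \eqref{e:Taylor} and \eqref{e:CS} yield
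\begin{align*}
|\E_0[Jhh']|&\le Cn^{-1/2}\xi(1+n\xi)^2e^{8n\delta^2}\mathcal D\,,\\
|\E_0[J(A-h)h']|+|\E_0[Jh(B-h')]|&\le Cn^{-1/2}\delta(1+n\xi)e^{8n\delta^2}\mathcal D\,,\\
|\E_0[J(A-h)(B-h')]|&\le C\delta^2e^{8n\delta^2}\mathcal D\,.
\end{align*}
Here $8n\delta^2\le n\delta/4$. Adding these bounds and integrating in $\delta$ by means of \eqref{e:beta}, we obtain
\begin{equation}\label{e:step1}
\E[AB;\,\delta\le\tfrac1{32}]\le Cn^{-1/2}\,\frac\theta n\,\mathcal D\,.
\end{equation}

By symmetry, it remains to bound $\E[(AB)_+;\Omega]$, where $\Omega=\{\alpha\ge\beta,\ \alpha\ge\delta_0\}$ and $\delta_0=\frac1{64}$. Note that \eqref{e:beta} gives
\begin{equation}\label{e:rare}
\E\Big[\frac1{\alpha(1-\alpha)};\,\alpha\ge\delta_0\Big]\le C\theta(1-\delta_0)^n\,.
\end{equation}

\emph{Step 2: the event $\Omega\cap\{\sigma\le n\}$.} Since $\sigma'\le m+\sigma$, here $|AB|\le|hh'|\le kk'e^{C\sqrt n+Cm/\sqrt n}$. By the Cauchy--Schwarz inequality, independence and \eqref{e:rare},
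\[
\E[|AB|;\,\Omega,\ \sigma\le n]\le\big(C\theta e^{-cn}\mathcal D\big)^{1/2}\,\E[k'^2\alpha(1-\alpha)]^{1/2}\,.
\]
By symmetry the last expectation equals $\E[k^2\beta(1-\beta)]$, and \eqref{e:relations} gives $\beta(1-\beta)\le\frac{rm}{(m+r)^2}+\alpha$. Given $\sigma$ and $m$, the variable $\log r$ has density at most $C\theta$, by \eqref{e:beta}. So the conditional expectation of $\beta(1-\beta)$ is at most $C\theta$, and
\begin{equation}\label{e:step2}
\E[|AB|;\,\Omega,\ \sigma\le n]\le C\theta e^{-cn}\mathcal D\,.
\end{equation}

\emph{Step 3: the event $\Omega\cap\{\sigma>n\}$.} Here $\beta<\frac12$. Let
\[
\Phi(x)=\beta\big((1+x)_+^{1/\beta}-1\big)-x\,.
\]
The arithmetic-geometric mean inequality gives $xB\le\Phi(x)+F_\beta(\eta')$ for all real $x$. For $M\ge1$ we have $\Phi''(Mx)\le M^{1/\beta-2}\Phi''(x)$, and $\Phi(0)=\Phi'(0)=0$, so $\Phi(Mx)\le M^{1/\beta}\Phi(x)$. Taking $x=MA$ yields
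\[
(AB)_+\le M^{-1}F_\beta(\eta')+M^{1/\beta}\Phi(A)\,.
\]
By \eqref{e:relations}, $1-\alpha=\beta(1+\frac mr)$. Also $r\ge\delta_0\sigma>\delta_0n$ and $\log\eta\le C\sigma/\sqrt n$. Hence, by \eqref{e:F},
\[
\Phi(A)=F_{1-\beta}\big(\eta^{1+m/r}\big)\le(1+\tfrac mr)^2\max(1,\eta)^{m/r}k^2\le e^{Cm/\sqrt n}k^2\,.
\]
Choose $M=e^{\delta_0^2m'/2}$. On $\Omega$, \eqref{e:relations} gives $m'\le m\beta/\delta_0$, so $M^{1/\beta}\le e^{\delta_0m/2}$. For large $n$,
\[
\E e^{(\delta_0/2+C/\sqrt n)m}\le(1-\delta_0)^{-n/2}\qquad\text{and}\qquad\E M^{-1}\le e^{-cn}\,.
\]
The independence in (i) and \eqref{e:rare} now give
\begin{equation}\label{e:step3}
\E[(AB)_+;\,\Omega,\ \sigma>n]\le e^{-cn}\mathcal G+C\theta e^{-cn}\mathcal D\,.
\end{equation}
Since $\frac\theta n\mathcal D\le2\mathcal G$, the estimates \eqref{e:step1}, \eqref{e:step2} and \eqref{e:step3} imply \eqref{e:goal} for large $n$, uniformly in $\theta$.
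\end{proof}

\section{Sharp Hardy--Littlewood--Sobolev inequality for general measures}\label{s:HLS}
In this section $C$ denotes an absolute constant. Put
\[
\tau=q-1=\frac\theta{n-\theta}\,,\qquad L_\theta=2^{-\theta}c_n^{2\theta/n}\mathbf A_\theta=2^{-\theta}c_n\frac{\Gamma(\frac n2-\theta)}{\Gamma(n-\theta)}\,.
\]
Then $L_{\theta-1}=(1-\tau)L_\theta$. Also $L_\theta=\E(2b)^{-\theta}\ge1$, where $b$ has law $\mathrm{Beta}(\frac n2,\frac n2)$.

For $\varepsilon\ge0$, define $I_\theta^\varepsilon\le I_\theta$ using the kernel $(|x-y|^2+2\varepsilon^2)^{-\theta}$. We call $G\ge0$ an \emph{$\varepsilon$-maximiser} if it has unit norm in $L^q(\mu)$, maximises $I^\varepsilon_\theta$ among such functions, and has $I_\theta^\varepsilon(G)<\infty$. If $\varepsilon>0$ and $\mu\ne0$ is compactly supported, one exists by compactness. Translations and dilations preserve this notion, up to rescaling $\varepsilon$, and preserve the maximal value.

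\subsection*{Centre of mass and second variation}
Let $\mu\in\mathcal M_n$ and let $G$ be an $\varepsilon$-maximiser. Define
\[
\psi(x)=1+|x|^2+\varepsilon^2\,,\qquad\omega(x)=\frac{(2x,\ 1-|x|^2-\varepsilon^2)}{\psi(x)}\in\R^{d+1}\,,\qquad\zeta=\omega(x)\cdot\omega(y)\,.
\]
Then $|\omega|\le1$ and $2(|x-y|^2+2\varepsilon^2)=\psi(x)\psi(y)(1-\zeta)$. For $z=(z',z_0)$ in the open unit ball of $\R^{d+1}$,
\begin{equation}\label{e:Lorentz}
\psi(x)\,\frac{1-z\cdot\omega(x)}{\sqrt{1-|z|^2}}=\frac{\ell^2+|x-x_0|^2+\varepsilon^2}\ell\,,\quad x_0=\frac{z'}{1+z_0}\,,\quad\ell=\frac{\sqrt{1-|z|^2}}{1+z_0}\,,
\end{equation}
and every pair $(x_0,\ell)$ arises in this way. Let $\mu_0=c_n\psi^{-n}\mu$. Writing the $(-n)$th power of the right-hand side of \eqref{e:Lorentz} as a Gamma integral and using \eqref{e:class}, we get
\begin{equation}\label{e:bubble}
\int\bigg(\frac{\sqrt{1-|z|^2}}{1-z\cdot\omega}\bigg)^n\dd\mu_0\le1\qquad(|z|<1)\,.
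\end{equation}
In particular $\mu_0(\R^d)\le1$.

The image of $G^q\mu$ under $\omega$ has no atoms, so it gives mass at most $\frac14$ to every sufficiently small ball. Consequently
\[
\int\log\frac{1-z\cdot\omega}{\sqrt{1-|z|^2}}\,G^q\,\dd\mu\ge-\frac14\log(1-|z|)-O(1)\qquad\text{as } |z|\to1\,,
\]
and the left-hand side attains a minimum. By \eqref{e:Lorentz}, after a translation and a dilation we may assume that the minimum is at $z=0$. Writing $G=(c_n\psi^{-n})^{1/q}H$, we then have
\begin{equation}\label{e:centre}
\int H^q\,\dd\mu_0=1\,,\qquad\int\omega H^q\,\dd\mu_0=0\,.
\end{equation}

Let $\nu=H\mu_0$, and let $\mathcal K$ be the operator with kernel $(1-\zeta)^{-\theta}$ with respect to $\mu_0$. Set
\begin{equation}\label{e:Lambda}
\Lambda=\iint(1-\zeta)^{-\theta}\,\dd\nu\dd\nu=2^{-\theta}c_n^{2\theta/n}I_\theta^\varepsilon(G)\,.
\end{equation}
The Euler--Lagrange equation is $\mathcal KH=\Lambda H^\tau$, and in particular $H>0$ almost everywhere. In view of \eqref{e:centre}, the second variation in the direction $\omega_jH$ gives
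\[
\iint(1-\zeta)^{-\theta}\omega_j(x)\omega_j(y)\,\dd\nu\dd\nu\le\tau\Lambda\int\omega_j^2H^q\,\dd\mu_0\,.
\]
Summing over $j$, we obtain
\begin{equation}\label{e:recursion}
(1-\tau)\Lambda\le\iint(1-\zeta)^{1-\theta}\,\dd\nu\dd\nu\,.
\end{equation}
When $\theta\le1$, we have $(1-\zeta)^{1-\theta}\le1-(1-\theta)\zeta$ and $\iint\zeta\,\dd\nu\dd\nu\ge0$. In that case
\begin{equation}\label{e:base}
(1-\tau)\Lambda\le\nu(\R^d)^2\le1\,.
\end{equation}

\begin{lemma}\label{l:apriori}
If $n$ is larger than an absolute constant, $\theta\in(0,1]$ and $\Lambda\ge1$, then $H\le C$ almost everywhere.
\end{lemma}

\begin{proof}
Note that $\frac\theta n\le\tau\le\frac{2\theta}n$. By \eqref{e:base}, $\int(H^q-H)\,\dd\mu_0\le\tau$. Since $\tau H\log H\le H^q-H$ and $H-H^q\le\tau$, it follows that
\begin{equation}\label{e:entropy}
\int H\log H\,\dd\mu_0\le1\,,\qquad\int|H^q-H|\,\dd\mu_0\le3\tau\,.
\end{equation}
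Fix $x$ and regard $\zeta$ as a function of $y$. Taking $z=\pm v\omega(x)$ in \eqref{e:bubble}, with $0<v\le\frac12$, gives $\int e^{\pm nv\zeta}\dd\mu_0\le e^{2nv^2/3}$. Thus $\mu_0(|\zeta|>v)\le2e^{-nv^2/3}$ for all $v>0$, and $\int e^{n\zeta^2/6}\dd\mu_0\le3$. Using the inequality $Hv\le H\log H+e^v$ together with \eqref{e:centre} and \eqref{e:entropy}, we deduce that
\begin{equation}\label{e:zeta}
\Big|\int\zeta\,\dd\nu\Big|\le3\tau\,,\qquad\int\zeta^2\,\dd\nu\le\frac Cn\,,\qquad\int_{\zeta>1/2}H^q\,\dd\mu_0\le\frac Cn\,.
\end{equation}

Let $E_v=\{1-\zeta<v\}$ for $0<v\le\frac12$. Taking $z=(1-v)\omega(x)$ in \eqref{e:bubble} gives $\mu_0(E_v)\le(4v)^{n/2}$. For $M\ge1$ put $H_M=H\mathbf 1_{H\le M}$. By H\"older's inequality and \eqref{e:zeta},
\[
\int_{E_v}H_M\,\dd\mu_0\le\min\Big\{M(4v)^{n/2},\ \frac Cn(4v)^{\theta/2}\Big\}\,.
\]
Integrate this against $\theta v^{-\theta-1}\dd v$ over $(0,\frac12)$, using the first bound for $v\le\frac14M^{-2q/n}$ and the second otherwise. The result is
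\begin{equation}\label{e:cap}
\begin{aligned}
\int\big((1-\zeta)^{-\theta}-2^\theta\big)_+H_M\,\dd\mu_0&\le C\tau M^\tau+\frac Cn(2^\theta M^\tau-1)\\
&\le C\tau+\frac Cn(M^\tau-1)\,.
\end{aligned}
\end{equation}

We first check that $H$ is bounded. By \eqref{e:cap}, $\mathcal KH_M\le\frac12M^\tau$ for all large $M$. The Euler--Lagrange equation then gives $H^\tau\le2\mathcal K(H-H_M)$ on $\{H>M\}$. Multiplying by $H$ and integrating,
\[
\|H-H_M\|_{L^q(\mu_0)}^q\le2\Lambda\|H-H_M\|_{L^q(\mu_0)}^2\,.
\]
Since $q<2$ and this norm tends to zero, it vanishes for large $M$.

Now take $M=\max(1,\|H\|_\infty)$. For $\zeta\in[-1,1)$,
\[
(1-\zeta)^{-\theta}\le1+\theta\zeta+C\theta\zeta^2+\big((1-\zeta)^{-\theta}-2^\theta\big)_+\,.
\]
So \eqref{e:zeta} and \eqref{e:cap} give $H^\tau\le\mathcal KH\le1+C\tau+\frac Cn(M^\tau-1)$. For large $n$ this implies $M^\tau\le1+C\tau$, and hence $M\le e^C$.
\end{proof}

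\begin{proof}[Proof of Theorem \ref{t:HLS}]
By monotone convergence, \eqref{e:HLS} follows once we show that $\Lambda\le L_\theta$ for every $\varepsilon$-maximiser. Once \eqref{e:HLS} is known, any normalised extremiser is a $0$-maximiser with $\Lambda=L_\theta$. We therefore consider an $\varepsilon$-maximiser, $\varepsilon\ge0$, satisfying \eqref{e:centre} and $\Lambda\ge L_\theta$, and argue by induction on $\lceil\theta\rceil$.

Suppose first that $\theta\le1$. Write $G=c_n^{1/q}\phi^{\theta-n}$. Lemma \ref{l:apriori} gives
\[
\phi=\psi H^{-q/n}\ge e^{-C/n}(1+|x|^2)\,.
\]
By \eqref{e:class}, the function $\eta$ of Corollary \ref{c:reduce} therefore satisfies $\eta(\sigma)\le Ce^{C\sigma/n}$, and $\E\eta(\sigma)=1$. Define $\kappa$ by $\log\kappa=\E[(\eta(\sigma)-1)\log\sigma]$. Since $\E\eta(\sigma)^2\le C$ and $\log\sigma$ has variance at most $C/n$, we have $|\log\kappa|\le C/\sqrt n$.

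Dilate $\mu$ by $\kappa$ and replace $\phi$ by $\kappa\phi(\cdot/\kappa)$. This does not change $\|G\|_{L^q(\mu)}$ or $I_\theta(G)$, and it replaces $\eta$ by
\[
\kappa^{n/2}e^{(1-\kappa)\sigma}\eta(\kappa\sigma)\le Ce^{(1-\kappa)(\sigma-\frac n2)+C\sigma/n}\,.
\]
The new $\eta$ satisfies \eqref{e:moments}, and hence all the hypotheses of Proposition \ref{p:gamma} with an absolute constant $K$. This fixes $n_0$. We conclude that
\[
\mathbf A_\theta\le I^\varepsilon_\theta(G)\le I_\theta(G)\le\mathbf A_\theta\Big(1-\frac\theta{2n}\E\big(\sqrt{\eta(\sigma)}-1\big)^2\Big)\,.
\]
So $\Lambda=L_\theta$, which proves \eqref{e:HLS} for $\theta\le1$.

The last display also shows that $\eta\equiv1$, and that equality holds in \eqref{e:pieces} for almost all $(a,a',t)$, hence for all by continuity. Let $X,Y$ be independent with law $\rho\mu$, where $\rho=e^{1-\phi}$. As $\eta\equiv1$, the variable $\phi(X)-1$ has law $\mathrm{Gamma}(\frac n2)$, so $S(\rho)=\frac n2$. Equality in \eqref{e:pieces} with $a=a'=1$ says that $\E e^{-t|X-Y|^2}=(1+2t)^{-n/2}$. Hence
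\[
\E|X-Y|^2=n\,,\qquad\E|X-Y|^4=n(n+2)\,.
\]
Translate so that $\E X=0$. Then $\E|X|^2=\frac n2=S(\rho)$, so equality holds in \eqref{e:Gibbs} with $\sigma=1$. This forces $\rho=e^{-|x|^2}$, that is, $\phi=1+|x|^2$ almost everywhere.

Let $\Sigma$ be the covariance matrix of $X$. Since $|X|^2+|Y|^2$ has law $\mathrm{Gamma}(n)$, we have $\E|X-Y|^4=n(n+1)+4\operatorname{tr}\Sigma^2$. Thus $\operatorname{tr}\Sigma=\frac n2$ and $\operatorname{tr}\Sigma^2=\frac n4$. By \eqref{e:class}, $\E e^{2y\cdot X}\le e^{|y|^2}$ for all $y$, so $\Sigma\le\frac12$. Therefore $2\Sigma$ is an orthogonal projection of rank $n$, and $\mu$ is carried by an $n$-plane. Letting $t\to\infty$ in \eqref{e:class} gives $\mu\le\pi^{-n/2}\mathcal H^n$ on this plane. As $\int e^{-|x|^2}\dd\mu=1$, the measure $\mu$ is flat, and $G$ has the stated form.

Now suppose that $\theta>1$, and put $\tilde q=\frac n{n-\theta+1}<q$. The identity \eqref{e:Lambda} holds for any exponent and any function. So \eqref{e:recursion}, the inductive hypothesis and H\"older's inequality give
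\[
(1-\tau)\Lambda\le\iint(1-\zeta)^{1-\theta}\,\dd\nu\dd\nu\le L_{\theta-1}\|H\|_{L^{\tilde q}(\mu_0)}^2\le L_{\theta-1}=(1-\tau)L_\theta\,.
\]
This proves \eqref{e:HLS}. For an extremiser, equality holds throughout. Then $\mu$ is flat by the inductive hypothesis, and $H$ is constant by the case of equality in H\"older's inequality. So $G$ is a multiple of $\psi^{\theta-n}$, which has the stated form on the support of $\mu$.

Conversely, flat measures and functions of the stated form give equality, by the last assertion of Corollary \ref{c:reduce} and invariance under translations and dilations.
\end{proof}

\begin{remarks}
(1) The size of $n$ was used only in Proposition \ref{p:gamma} and Lemma \ref{l:apriori}. For any $n>0$ and $\theta\le1$ with $\theta<\frac n2$, \eqref{e:base} gives $\Lambda\le L_\theta/L_{\theta-1}$. By H\"older's inequality, $1=L_{-1}\le L_{\theta-1}^{1/(1+\theta)}L_{-2}^{\theta/(1+\theta)}$, and $L_{-2}=\frac{n+2}{n+1}$. Hence $\Lambda\le\frac{n+2}{n+1}L_\theta$, and the inductive step preserves this factor. Thus \eqref{e:trace} and \eqref{e:HLS} hold for every $n>0$ if their constants are multiplied by $\frac{n+2}{n+1}$.

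(2) We expect Theorem \ref{t:trace} to hold as stated for all $n>0$. When $n$ is not an integer there are no cases of equality, and we do not know whether the constant can be lowered.
\end{remarks}

\begin{thebibliography}{99}

\bibitem{Adams} D. R. Adams, \emph{Traces of potentials arising from translation invariant operators}, Ann. Scuola Norm. Sup. Pisa \textbf{25} (1971), 203--217.

\bibitem{Beckner} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. \textbf{102} (1975), 159--182.

\bibitem{Becknermulti} W. Beckner, \emph{Functionals for multilinear fractional embedding}, Acta Math. Sin. (Engl. Ser.) \textbf{31} (2015), 1--28.

\bibitem{BMS} N. Bez, S. Machihara, M. Sugimoto, \emph{Extremisers for the trace theorem on the sphere}, Math. Res. Lett. \textbf{23} (2016), 633--647.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, \emph{Best constants in Young's inequality, its converse, and its generalization to more than three functions}, Adv. Math. \textbf{20} (1976), 151--173.

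\bibitem{Brendle} S. Brendle, \emph{The logarithmic Sobolev inequality for a submanifold in Euclidean space}, Comm. Pure Appl. Math. \textbf{75} (2022), 449--454.

\bibitem{Case} J. S. Case, \emph{The Frank--Lieb approach to sharp Sobolev inequalities}, Commun. Contemp. Math. \textbf{23} (2021), 2050015.

\bibitem{CaseM} J. S. Case, D. Mengesha, \emph{The sharp $L^2$-Michael--Simon inequality}, arXiv:2610.12309.

\bibitem{Cianchi} A. Cianchi, \emph{Moser--Trudinger trace inequalities}, Adv. Math. \textbf{217} (2008), 2005--2044.

\bibitem{CM} T. H. Colding, W. P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. \textbf{175} (2012), 755--833.

\bibitem{FM} L. Fontana, C. Morpurgo, \emph{Adams inequalities on measure spaces}, Adv. Math. \textbf{226} (2011), 5066--5119.

\bibitem{FL} R. L. Frank, E. H. Lieb, \emph{A new, rearrangement-free proof of the sharp Hardy--Littlewood--Sobolev inequality}, in Spectral Theory, Function Spaces and Inequalities, Birkh\"auser, 2012, 55--67.

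\bibitem{Gross} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. \textbf{97} (1975), 1061--1083.

\bibitem{Hersch} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970), 1645--1648.

\bibitem{Lieb} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. \textbf{118} (1983), 349--374.

\bibitem{RS} M. Ruzhansky, M. Sugimoto, \emph{Trace theorems: critical cases and best constants}, Proc. Amer. Math. Soc. \textbf{143} (2015), 227--237.

\end{thebibliography}

\end{document}
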